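\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[left=2cm,right=2cm,top=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\setlist{topsep=.2ex,itemsep=.2ex}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\proj}{proj}
\let\phi\varphi
\let\hat\widehat
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
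\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bZ}{\mathbf Z}

\title{\bf Linear Moufang sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the infinite proper Moufang sets with nilpotent root groups whose little projective group is linear over some field. Nothing is assumed about the field or about the representation.

We prove three theorems. (1) These Moufang sets are the fixed point sets of a Galois group, possibly enlarged by a polarity, on a split building of mixed type. (2) Each of them is algebraic, mixed or twisted. The mixed ones need characteristic $2$, and the twisted ones come from polarities in types $\mathsf B_2$, $\mathsf G_2$ and $\mathsf F_4$. (3) The Moufang set determines the ambient algebraic group up to a field isomorphism and an isogeny.

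It follows that the root groups have class at most $3$, and that abelian root groups come from quadratic Jordan division algebras.
\end{abstract}

\tableofcontents

\section*{Introduction}

A Moufang set is a doubly transitive permutation group together with a normal subgroup of a point stabilizer, the root group, which acts regularly on the other points. Moufang sets are the Moufang buildings of rank one. In higher rank, the irreducible spherical Moufang buildings were classified by Tits and Weiss \cite{Tits74,TW}. In rank one the finite examples are known \cite{Shult,HKS}, but no general classification exists.

The list of infinite examples has grown slowly. At first it contained the algebraic and classical groups of rank one. The groups of Suzuki and Ree were added around 1960, the doubly twisted Moufang sets of type $\mathsf F_4$ in 2006 \cite{MVM06}, and the Moufang sets of mixed type $\mathsf F_4$ later still \cite{CDM}. Naert \cite{Naert} showed that twisted and mixed groups can be treated as group schemes in their own right, and expressed the hope that groups of this kind will account for all Moufang buildings which are not classical. He also reports that Tits hoped for a classification in rank one, and that most experts consider it a distant prospect.

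All the late additions to the list are groups of matrices over a field, with nilpotent root groups. They were hard to find because they are not the groups of rational points of a reductive group in the usual sense. So one may ask whether the general linear groups hide any more of them. We prove that they do not: \emph{an infinite proper Moufang set with nilpotent root groups and a linear little projective group is algebraic, mixed or twisted.} Nilpotence is the customary axiom for split BN-pairs and for Timmesfeld's abstract rank one groups \cite{Tim}, so this classifies the linear groups of either kind. We make no claim about non-linear groups, such as $\mathsf{PSL}_2$ over a division ring of infinite dimension over its center.

The ambient algebraic group is easy to obtain as a Zariski closure. The real problem is that no ground field is given, and that a Zariski dense subgroup of a unipotent group can be very small. We find the field as the center of a ring of operators on the center of a root group. The Moufang axiom then produces a torus over this field \emph{inside the abstract group}. The same ring tells us whether the group is twisted, and if so it supplies the square root of the Frobenius.

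The second idea is a substitute for base change. We take the Zariski closure again, this time over a separably closed field that is deliberately chosen too small. This closure remembers the inseparable phenomena which the ordinary closure destroys, and its root elements generate a split mixed group. Finally, the torus shows that the original root group is the full group of fixed points in its closure. Characteristics $2$ and $3$ are treated together with all the others, and we use no classification of Moufang polygons, nonassociative algebras or pseudo-reductive groups.

\subsection*{Organisation of the paper}
\begin{enumerate}
\item Section~\ref{sec:prelim} fixes notation, describes the buildings which appear in the answer, and proves a lemma on fields.
\item Section~\ref{sec:field} attaches to a linear Moufang set an algebraic group, a field, a Galois group and a torus. The outcome is Proposition~\ref{prop:galois}.
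\item Section~\ref{sec:base} constructs the building (Proposition~\ref{prop:datum}) and recovers the root group from it (Proposition~\ref{prop:fixed}).
\item Section~\ref{sec:main} states and proves Theorems~\ref{thm:descent}, \ref{thm:list} and \ref{thm:unique}. Their statements can be read right after Section~\ref{sec:prelim}.
\item Section~\ref{sec:history} discusses earlier work and the origin of the methods.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Moufang sets}

A \emph{Moufang set} is a set $X$ with at least three elements and a family of \emph{root groups} $U_x\leq\mathrm{Sym}(X)$, $x\in X$. One requires that $U_x$ fixes $x$ and is regular on $X\setminus\{x\}$, and that $gU_xg^{-1}=U_{gx}$ for all $g$ in the \emph{little projective group} $G=\langle U_x\mid x\in X\rangle$. We refer to \cite{DMS} for background. We call $X$ \emph{linear} if $G$ embeds in $\mathsf{GL}_n(K)$ for some $n$ and some field $K$.

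We fix two points $\infty$ and $0$, an element $w\in G$ which swaps them, and write $U=U_\infty$, $U^-=U_0$ and $H=G_\infty\cap G_0$. The Moufang set is \emph{proper} if $H\neq1$. We have
\[ G=\langle U,U^-\rangle,\qquad G_\infty=HU,\qquad G=U^-HU\sqcup wHU. \]
For $1\neq u\in U$, the set $U^-uU^-\cap wH$ consists of one element $\mu(u)$.

\begin{lemma}\label{lem:normal}
Let $X$ be infinite and proper, with $U$ nilpotent. If $1\neq N\trianglelefteq G$, then $N$ is infinite and not solvable, and $G/N$ is nilpotent.
\end{lemma}
\begin{proof}
The group $N$ is transitive. So it is infinite, and $NU$ contains all root groups, whence $G=NU$. If $N$ were solvable we could take it abelian, hence regular. Then $G=NU$ would give $G_\infty=U$, so $H=1$.
\end{proof}

\subsection{Groups}\label{sec:groups}

Boldface letters denote linear algebraic groups over an algebraically closed field $\Omega$, identified with their groups of points; our reference is \cite{Borel}. We write $p$ for the characteristic exponent, so $p=1$ in characteristic $0$, and $\Fr$ for the map $t\mapsto t^p$.

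Let $\bG$ be simple of adjoint type, with a pinning. Thus we have a maximal torus $\bT$, a Borel subgroup $\bB$, a root system $\Phi$ and root elements $x_\alpha(v)$ satisfying Chevalley's relations \cite{Steinberg}. We put $n_\alpha(v)=x_\alpha(v)x_{-\alpha}(-v^{-1})x_\alpha(v)$. Products over positive roots are taken in a fixed order of increasing height. The \emph{type} of a parabolic subgroup is the set of simple roots outside its Levi factor, so that smaller groups have larger types.

The group $\Aut(\Omega)$ acts on $\bG$ by $\phi(x_\alpha(v))=x_\alpha(\phi(v))$. We call $\bG$ \emph{self-dual} if it is of type $\mathsf B_2$ or $\mathsf F_4$ with $p=2$, or of type $\mathsf G_2$ with $p=3$. In that case there is an involution $\alpha\mapsto\bar\alpha$ of $\Phi$ which swaps long and short roots, and an isogeny $\pi:\bG\to\bG$ with
\[ \pi(x_\alpha(v))=x_{\bar\alpha}(\pm v)\quad(\alpha\text{ long}),\qquad \pi(x_\alpha(v))=x_{\bar\alpha}(\pm v^p)\quad(\alpha\text{ short}). \]
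It preserves $\bT$ and $\bB$, commutes with $\Aut(\Omega)$, and satisfies $\pi^2=\Fr$. By the isogeny theorem, every isogeny $\bG\to\bG$ is an algebraic automorphism composed with a power of $\Fr$ or, in the self-dual case, of $\pi$.

A \emph{semi-linear automorphism} of $\bG$ is a map $a\phi$ (\emph{even}) or, in the self-dual case, $a\pi\phi$ (\emph{odd}), where $a$ is an algebraic automorphism and $\phi\in\Aut(\Omega)$. We call $\phi$ its \emph{field part}. These maps form a group of homeomorphisms of $\bG$.

For a subfield $E\subseteq\Omega$, let $\bT(E)$ be the group of $t\in\bT$ with $\alpha(t)\in E$ for all roots $\alpha$.

\begin{lemma}\label{lem:torus}
Let $E$ be infinite and let $Y\leq R_u\bB$ be a subgroup normalized by $\bT(E)$. Then $Y=\prod_{\alpha>0}x_\alpha(Y_\alpha)$ for certain $E$-subspaces $Y_\alpha\subseteq\Omega$.
\end{lemma}
\begin{proof}
Put $Y_\alpha=\{v\mid x_\alpha(v)\in Y\}$. Since $\bG$ is adjoint, $\alpha(\bT(E))=E^\times$, so $Y_\alpha$ is an $E$-subspace. It suffices to show that the first nontrivial factor of any $y\in Y$ lies in $Y$. Write $y=x_\alpha(v)x_\beta(v')y'$, where $\beta$ comes after $\alpha$ and $y'$ lies in the product $N$ of the root groups after $\beta$. The group $N$ is normal in $\bB$. Choose $t\in\bT(E)$ with $\beta(t)=1\neq\alpha(t)$. Then $tyt^{-1}y^{-1}\in x_\alpha((\alpha(t)-1)v)N$, and a $\bT(E)$-conjugate of this element lies in $Y\cap x_\alpha(v)N$. We repeat this until no roots are left.
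\end{proof}

\subsection{Buildings}\label{sec:buildings}

\begin{definition}
A \emph{mixing datum} for $\bG$ is a family $V=(V_\alpha)_{\alpha\in\Phi}$ of additive subgroups of $\Omega$ such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $1\in V_\alpha$, and $V_\alpha$ depends only on the length of $\alpha$;
\item $\prod_{\alpha>0}x_\alpha(V_\alpha)$ is a group;
\item if $0\neq v\in V_\alpha$, then $v^{-1}\in V_\alpha$ and $n_\alpha(v)$ permutes the groups $x_\beta(V_\beta)$.
\end{enumerate}
We let $\bG(V)$ be the group generated by all $x_\alpha(V_\alpha)$, and $\Delta(V)$ the set of $\bG(V)$-conjugates of the proper parabolic subgroups of $\bG$ which contain $\bT$.
\end{definition}

The axioms make the groups $x_\alpha(V_\alpha)$ into a root group datum, and $\Delta(V)$ is its building. We call it a \emph{split building of mixed type}. If all $V_\alpha$ equal one field $K$, it is the building of the split group over $K$. With two different fields we get the buildings of \cite[10.3.2]{Tits74}; for the general case see also \cite[\S8]{NS}. We will use the following consequences of the Bruhat decomposition.
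\begin{itemize}
\item Any two members of $\Delta(V)$ can be conjugated simultaneously by $\bG(V)$ so as to contain $\bT$. In particular $\Delta(V)$ is closed under the projections $\proj_\bQ\bQ'=(\bQ\cap\bQ')R_u\bQ$.
\item For $\bQ\in\Delta(V)$, the group $\bG(V)\cap R_u\bQ$ is regular on the members of $\Delta(V)$ opposite to $\bQ$. If $\bQ\supseteq\bB$, this group is the product of the $x_\alpha(V_\alpha)$ contained in $R_u\bQ$.
\end{itemize}

\begin{lemma}\label{lem:fields}
The group $V_\alpha$ is a field if $p\neq2$, or if the diagram has two adjacent nodes of the length of $\alpha$. All $V_\alpha$ are equal to one field, unless $p=2$ and the type is $\mathsf A_1$, $\mathsf B_n$, $\mathsf C_n$ or $\mathsf F_4$, or $p=3$ and the type is $\mathsf G_2$.
\end{lemma}
\begin{proof}
The identities $v/n=(nv^{-1})^{-1}$ and $v^2=v-(v^{-1}+(1-v)^{-1})^{-1}$ show that $V_\alpha$ is a vector space over the prime field and is closed under squaring. So it is a field if $p\neq2$. A simple edge gives $V_\alpha V_\alpha\subseteq V_\alpha$ by the commutator relations. At an edge of multiplicity $m>1$ these relations give $V_>V_<\subseteq V_<$ and $mV_<V_<\subseteq V_>$, where $V_>$ and $V_<$ belong to the long and short roots. If $p\neq m$, it follows that $V_>=V_<$ is a field.
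\end{proof}

\begin{definition}
A \emph{descent datum of rank one} is a triple $(\bG,V,\Gamma)$, where $V$ is a mixing datum and $\Gamma$ is a group of semi-linear automorphisms preserving $\bG(V)$ and $\Delta(V)$, such that the fixed set $\Delta(V)^\Gamma$ has at least three members and these are pairwise opposite.
\end{definition}

\begin{lemma}\label{lem:converse}
For such a datum, $\Delta(V)^\Gamma$ is a linear Moufang set with the nilpotent root groups $U_\bQ=(\bG(V)\cap R_u\bQ)^\Gamma$.
\end{lemma}
\begin{proof}
If $\bQ,\bQ',\bQ''$ are fixed and distinct, the unique element of $\bG(V)\cap R_u\bQ$ taking $\bQ'$ to $\bQ''$ is fixed too. So we have a Moufang set. Its little projective group embeds in the linear algebraic group $N_\bG(\bD)/\bD$, where $\bD$ is the intersection of all members of $\Delta(V)^\Gamma$.
\end{proof}

\subsection{Fields}

Let $k$ be an infinite field with an endomorphism $\theta$. We allow two cases: either $\theta=\Fr$, or $p>1$ and $\theta^2=\Fr$, in which case $\theta$ is called a \emph{Tits endomorphism}. We identify $\theta$ with the number $p$, respectively $\sqrt p$, and write $t^{m+n\theta}=t^m\theta(t)^n$. In this way $k^\times$ is a module over the ring of \emph{exponents} $\mathbb Z[\theta]$. Every nonzero exponent divides a positive integer, so the module is faithful.

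Consider a finite family $(e_i)_{i\in I}$ of nonzero exponents. We put $i$ and $j$ in the same \emph{class} if $e_i/e_j\in\theta^{\mathbb Z}$. For a class $c$ we write $e_i=\theta^{n_i}e_c$ for $i\in c$, with $\min n_i=0$. For $t\in k$, let $[t]_c\in k^I$ have the components $t^{\theta^{n_i}}$ for $i\in c$, and $0$ for $i\notin c$.

\begin{lemma}\label{lem:exponents}
\begin{enumerate}[label={\rm(\roman*)}]
\item The $n$-th powers in $k$ generate $k^q$ as an additive group, where $q$ is the largest power of $p$ dividing $n$.
\item Let $A\subseteq k^I$ be the ring generated by the elements $(t^{e_i})_{i\in I}$, $t\in k^\times$. There is a power $q_0$ of $p$ such that $[t]_c\in A$ for all classes $c$ and all $t\in k^{q_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We may assume $q=1$. The additive span $D$ of the $n$-th powers is an infinite ring, and a field because $x^{-1}=x^{n-1}(x^{-1})^n$. For $x\in k$ the polynomial $(x+T)^n$ maps $D$ into $D$. So its coefficients lie in $D$, and $x\in D$.

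(ii) Choose exponents $e_i'$ such that $m_i=e_ie_i'$ is a positive integer. By (i) there is a $q_0$ such that the $i$-th projection $k_i$ of $A$ contains $k^{q_0}$ for every $i$. So $k_i$ is a field, and the kernel $\mathfrak m_i$ of the projection is a maximal ideal. Within a class, the projections differ by the expected powers of $\theta$. By the Chinese remainder theorem it remains to show that $\mathfrak m_i=\mathfrak m_j$ only if $i$ and $j$ are in the same class.

If $\mathfrak m_i=\mathfrak m_j$, we get an isomorphism $\phi:k_i\to k_j$ with $\phi(t^{e_i})=t^{e_j}$. Extend it to an embedding of $k$ into its algebraic closure. Then $\phi(t)^{m_i}=t^{e_i'e_j}$. So the additive group of all $(\phi(t),t)$, respectively $(\phi(t),t,t^\theta)$, is not Zariski dense, and a nonzero additive polynomial vanishes on it. By the linear independence of characters, $\phi=\theta^n$ for some $n\in\mathbb Z$. Hence $e_j=\theta^ne_i$.
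\end{proof}

\section{Finding the group and the field}\label{sec:field}

Throughout Sections~\ref{sec:field} and~\ref{sec:base}, $X$ is an infinite, proper, linear Moufang set with nilpotent root groups.

\subsection{The envelope}

\begin{proposition}\label{prop:closure}
The group $G$ embeds as a dense subgroup of a simple algebraic group $\bG$ of adjoint type. For every such embedding there are opposite proper parabolic subgroups $\bP$, $\bP^-$ such that the closures of $U$, $U^-$ and $H$ are
\[ \bU=R_u\bP,\qquad \bU^-=R_u\bP^-,\qquad \bL=\bP\cap\bP^-. \]
\end{proposition}
\begin{proof}
\textbf{Step 1: a dense cell.} Let $\bG$ be the closure of $G$ in a faithful representation. By Lemma~\ref{lem:normal} we may divide out the radical, and then the finite kernel of the action on the identity component. So we may assume that $\bG^\circ$ is semi-simple of adjoint type and $\bG\subseteq\Aut(\bG^\circ)$. The rest of the proof applies to any dense embedding of this kind.

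Let $\bU$, $\bU^-$, $\bH$ be the closures of $U$, $U^-$, $H$. The group $\bH\bU$ normalizes the nontrivial connected nilpotent group $\bU^\circ$, so it has smaller dimension than $\bG$. Since $G=U^-HU\cup wHU$, it follows that
\begin{equation}\label{eq:dense}
(\bU^-)^\circ\,\bH^\circ\,\bU^\circ\text{ is dense in }\bG^\circ.
\end{equation}

\textbf{Step 2: $\bU^\circ$ is unipotent.} Let $\bS$ and $\bS^-$ be the maximal tori of the nilpotent groups $\bU^\circ$ and $(\bU^-)^\circ$. Then $\bS$ is normal, hence central, in $\bH^\circ\bU^\circ$, and $\bS^-$ is central in $(\bU^-)^\circ$. Suppose $\bS\neq1$. We project to a simple factor $\bG_1$ in which $\bS$ survives and keep the notation for the images. The centralizer $\bM$ of $\bS$ is a Levi factor of a proper parabolic subgroup $\bQ$, and $(\bU^-)^\circ\bM$ is dense in $\bG_1$.

If $\bS^-=1$, then the unipotent group $(\bU^-)^\circ$ has a dense orbit on the affine variety $\bG_1/\bM$. Such an orbit is closed. So the group is transitive on $\bG_1/\bQ$, contrary to Borel's fixed point theorem.

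Otherwise, take nontrivial cocharacters $\nu$ of $\bS$ and $\nu'$ of $\bS^-$. For each $t$, the characteristic polynomial of $\Ad(\nu'(t)g\nu(t)g^{-1})$ is constant for $g\in(\bU^-)^\circ\bM$, hence for $g\in\bG_1$. After conjugating $\nu$ and $\nu'$ into one maximal torus, we see that $\sum_\alpha\langle\alpha,\nu'+v\nu\rangle^2$ does not depend on the element $v$ of the Weyl group. So the invariant inner product $(\nu',v\nu)$ does not depend on $v$, and it is $0$ by averaging. This is impossible, because the Weyl group acts irreducibly.

\textbf{Step 3: the parabolic subgroups.} By \cite{BT71} there is a parabolic subgroup $\bP$ of $\bG^\circ$ with $\bU^\circ\subseteq R_u\bP$, which is stable under all automorphisms that preserve $\bU^\circ$. Put $\bP^-=w\bP w^{-1}$. Then $\bH^\circ\subseteq\bP\cap\bP^-$, and $R_u\bP^-\cdot\bP$ is dense by \eqref{eq:dense}. Counting dimensions, $R_u\bP^-\cap\bP$ is finite. Looking at the roots of a maximal torus in $\bP\cap\bP^-$, we conclude that $\bP$ and $\bP^-$ are opposite. Now \eqref{eq:dense} is a dense subset of the big cell $R_u\bP^-\times\bL\times R_u\bP$, so its three factors are $R_u\bP^-$, $\bL$ and $R_u\bP$.

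\textbf{Step 4: connectedness.} Let $u\in\bU$. It normalizes $\bP$, and after multiplying by an element of $\bU^\circ=R_u\bP$ we may assume that it normalizes $\bL$. As $\bL$ is connected and normalizes $\bU$, we get $[u,\bL]\subseteq\bU^\circ\cap\bL=1$. An automorphism of $\bG^\circ$ which centralizes a maximal torus belongs to that torus. Now $\alpha(u)=1$ for the roots of $\bL$, and also for the roots of $\bU^\circ$ because $\bU$ is nilpotent. So $u=1$.

Therefore $\bU$ is connected, and so is $\bG$. The projection of $G$ to a simple factor is not nilpotent, so it is faithful by Lemma~\ref{lem:normal}.
\end{proof}

The \emph{eigenvalue field} of a dense embedding $G\subseteq\bG$ is the algebraic closure in $\Omega$ of the field generated by the eigenvalues of $\Ad(g)$, $g\in G$. It contains the eigenvalues in every representation of $\bG$, and it does not change under isogenies. We call the embedding an \emph{envelope} if $\bG$ is simple of adjoint type and the eigenvalue field is $\Omega$.

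\begin{lemma}
There exists an envelope.
\end{lemma}
\begin{proof}
Let $\Omega_0$ be the eigenvalue field of an embedding as in Proposition~\ref{prop:closure}, and let $\rho$ be a nontrivial irreducible representation of $\bG$. By Burnside's theorem $\rho(G)$ contains a basis of the matrix algebra. The trace form shows that the $\Omega_0$-span of this basis contains $\rho(G)$, so this span is a matrix algebra over $\Omega_0$. After conjugation, $\rho(G)\subseteq\mathsf{GL}_n(\Omega_0)$. Then $\rho(\bG)$ is defined over $\Omega_0$, and we take its adjoint quotient.
\end{proof}

We fix an envelope, and a pinning with $\bT\subseteq\bL$ and $\bB\subseteq\bP$. The closures $\bP_x$ of the stabilizers $G_x$ are pairwise opposite. Since $w\bP$ misses the big cell,
\begin{equation}\label{eq:cell}
G\cap\bU^-\bL\bU=U^-HU.
\end{equation}
We write $J$ for the type of $\bP$, $\Psi$ for the set of roots of $\bU$, and $\bS$ for the center of $\bL$, which is a torus. Let $\lambda$ be the cocharacter of $\bS$ which pairs to $1$ with the simple roots in $J$ and to $0$ with the others. We call $\langle\alpha,\lambda\rangle$ the \emph{level} of $\alpha$. The cocharacter $\lambda$ depends only on the pair $(\bP,\bP^-)$, and $w$ inverts it.

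The following lemma is our source of central elements of $H$.

\begin{lemma}\label{lem:mu}
Let $s\in\bS$ be inverted by $w$. If $sus^{-1}\in U$ for one element $1\neq u\in U$, then $s^2\in H$.
\end{lemma}
\begin{proof}
The product map $\bU^-\times w\bL\times\bU^-\to\bG$ is injective. Hence $\mu(sus^{-1})=s\mu(u)s^{-1}=s^2\mu(u)$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $\rho:G\to\bG$ and $\rho':G\to\bG'$ be envelopes over $\Omega$ and $\Omega'$. Let $\chi$, $\chi'$ be non-constant regular functions on $\bL$, $\bL'$, defined over the prime field. Suppose that $\phi$ embeds $\Omega$ in an algebraically closed extension $K$ of $\Omega'$, and that
\[ \phi(\chi(\rho h))=\chi'(\rho'h)\quad\text{for all }h\in H. \]
Then $\phi(\Omega)=\Omega'$ and $\rho'=\psi\circ\phi\circ\rho$, where $\psi$ is a bijective isogeny composed with an integral power of $\Fr$. Moreover, $\chi'\circ\psi=\chi$.
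\end{lemma}
\begin{proof}
Let $\bD$ be the closure of $(\phi\rho,\rho')(G)$ in $\bG(K)\times\bG'(K)$. If $\bD$ were the whole product, then $U^-HU$ would be dense in it, so $H$ would be dense in $\bL(K)\times\bL'(K)$. This contradicts the hypothesis. Now $\bD$ maps onto both factors, and these are simple as abstract groups. So both projections are bijective isogenies, and $\bD$ is the graph of a map $\psi$. A power of the Frobenius factors through any bijective isogeny, so $\psi$ has the stated form. Comparing eigenvalue fields gives $\phi(\Omega)=\Omega'$, and we may then take $K=\Omega'$. The last equality holds on the dense subgroup $\phi\rho(H)$ of $\bL(K)$.
\end{proof}

\subsection{The center of a root group}\label{sec:center}

A nontrivial $H$-invariant subgroup $Z$ of the center of $U$ will be called \emph{minimal} if all its nontrivial $H$-invariant subgroups are dense in its closure $\bZ$. For reasons of dimension, every nontrivial $H$-invariant central subgroup contains a minimal one. We fix a minimal $Z$. Let $\Lambda$ be the image of $\mathbb Z[H]$ in $\End(Z)$, and $C$ the center of $\Lambda$. By density, $\Lambda$ acts on $\bZ$ by algebraic endomorphisms.

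The group $\bZ$ is central in $\bU$ and normalized by $\bL$. By Lemma~\ref{lem:torus} it is a product of root groups. The filtration of $\bU$ by levels has quotients on which $\bL$ acts linearly. We intersect it with $\bZ$ and refine it to an $\bL$-stable series
\[ \bZ=\bZ_0\supset\bZ_1\supset\dots\supset\bZ_r=1 \]
whose quotients $W_i=\bZ_{i-1}/\bZ_i$ are irreducible $\bL$-modules. Their weights form disjoint subsets $\Psi_i\subseteq\Psi$. The trace $\chi_i$ of $W_i$ restricts to $\sum_{\alpha\in\Psi_i}\alpha$ on $\bT$, so it is non-constant and defined over the prime field.

\begin{proposition}\label{prop:trace}
The ring $C$ is an infinite domain, and $\Lambda\otimes_CF$ is a central simple algebra over its field of fractions $F$. There are embeddings $\iota_i:F\to\Omega$ such that $c\in C$ acts on the root groups of $\Psi_i$ as the scalar $\iota_i(c)$, and
\[ \chi_i(h)=\iota_i(\Trd h)\quad\text{for all }h\in H. \]
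\end{proposition}
\begin{proof}
By minimality $Z\cap\bZ_1=1$, so $\Lambda$ acts faithfully on $W_1$. Since $H$ is dense in $\bL$, the image of $\Lambda$ spans $\End(W_i)$ for every $i$. So $\Lambda$ is a prime ring with a polynomial identity. The theorem of Posner and Rowen \cite[\S1.7]{Rowen} says that such a ring becomes a finite-dimensional central simple algebra when the nonzero elements of its center are inverted.

An element $0\neq c\in C$ commutes with $\bL$. The root group of $\alpha$ is the centralizer of $\ker\alpha$ in $\bZ$, so $c$ preserves it and acts on it by a scalar. By Schur's lemma this scalar $\iota_i(c)$ is the same for all $\alpha\in\Psi_i$. It is nonzero, because $cZ$ is dense in $\bZ$ by minimality. So $\iota_i$ extends to $F$. The map $(\Lambda\otimes_CF)\otimes_{F,\iota_i}\Omega\to\End(W_i)$ is onto, hence an isomorphism, and this gives the formula for $\chi_i$. Finally $F$ is infinite because $\chi_1(H)$ is.
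\end{proof}

\begin{definition}
We let $\Gamma$ be the group of semi-linear automorphisms of $\bG$ which fix $G$ pointwise, and $\Gamma_0$ its subgroup of even elements. We say that we are in the \emph{twisted case} if $\Gamma\neq\Gamma_0$.
\end{definition}

Every element of $\Gamma$ preserves $\bP$, $\bP^-$ and $\bZ$. Suppose that $\sigma=a\pi\phi\in\Gamma$ is odd. All algebraic automorphisms of a self-dual group are inner. It follows that $\pi$ preserves $\bP$ and $\bP^-$, that $a\in\bL$, and that $\pi$ preserves $\bZ$. For the same reason $a\in\bL$ for the even elements $a\phi\in\Gamma$. Now $\pi$ acts on the character group of $\bS$ with square $p$, so it has no eigenvector. Thus in the twisted case
\begin{equation}\label{eq:independent}
\alpha|_\bS\text{ and }\bar\alpha|_\bS\text{ are linearly independent for all }\alpha\in\Psi.
\end{equation}
Also $w$ inverts all of $\bS$ in this case, because the Weyl group contains $-1$.

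\begin{proposition}\label{prop:dichotomy}
In the untwisted case $r=1$. In the twisted case $r=2$ and $\Psi_2=\overline{\Psi}_1$. In both cases $C$ is a field.
\end{proposition}
\begin{proof}
First we note that $r=1$ if $\bG$ is simply laced. If $\alpha$ is a root of $\bZ$ and $\beta$ is a simple root with $\alpha+\beta\in\Phi$, then the two root groups do not commute, so $\beta$ is a root of $\bL$. Since $\alpha+\beta$ is the reflection of $\alpha$ in $\beta$, all roots of $\bZ$ are conjugate to the highest root under the Weyl group of $\bL$.

Now let $i\neq j$. Extend $\iota_j\iota_i^{-1}$ to an embedding $\phi$ of $\Omega$ in a larger algebraically closed field. By Proposition~\ref{prop:trace} and Lemma~\ref{lem:compare} we obtain an element $\psi\phi\in\Gamma$ with $\chi_j\circ\psi=\chi_i$. After composition with an inner automorphism from $\bL$, the map $\psi$ preserves $\bT$ and $\bB$. It then induces a similarity of the space spanned by $\Phi$, which maps $\Psi_j$ onto $\Psi_i$. As $\bG$ is not simply laced, this similarity is induced by a power of $\Fr$ or $\pi$. It is not the identity, and its ratio is a ratio of root lengths. So it is induced by $\pi^{\pm1}$. This means that $\psi\phi$ is odd and $\Psi_i=\overline{\Psi}_j$. As this holds for all $i\neq j$, we have $r\leq2$, with equality only in the twisted case. Conversely, $\bS$ acts on $W_1$ through a single character, so \eqref{eq:independent} rules out $r=1$ in the twisted case.

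Let $0\neq c\in C$. There is an $s\in\bS$, inverted by $w$, which acts on $\bZ$ as $c$ does. For $r=1$ take a suitable $\lambda(t)$, and for $r=2$ use \eqref{eq:independent}. By Lemma~\ref{lem:mu} we have $s^{-2}\in H$. So $c^{-2}\in C$, and $c$ is invertible.
\end{proof}

\subsection{The Galois group and the torus}

\begin{proposition}\label{prop:galois}
There is an infinite subfield $k\subseteq\Omega$ with an endomorphism $\theta$, which is $\Fr$ in the untwisted case and a Tits endomorphism in the twisted case, such that the following hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item The extension $\Omega/k$ is algebraic, and taking field parts is an isomorphism $\Gamma_0\to\Aut(\Omega/k)$. The field part of an odd element of $\Gamma$ induces $\theta^{-1}$ on the perfect closure $k_\infty$ of $k$.
\item For every $t\in k^\times$, the group $H$ contains the element $\eta(t)\in\bS$ defined by $\alpha(\eta(t))=t^{e(\alpha)}$, where
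\[ e(\alpha)=\begin{cases}2\langle\alpha,\lambda\rangle&\text{in the untwisted case,}\\ 2\langle\alpha,\lambda\rangle\theta+2\langle\alpha,\pi\circ\lambda\rangle&\text{in the twisted case.}\end{cases} \]
In the twisted case $e(\alpha)=\theta\,e(\bar\alpha)$ for all long roots $\alpha$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Put $k_1=\iota_1(C)$. As $\Lambda$ is central simple over $C$, this field is spanned additively by $\chi_1(H)$. Let $\gamma=a\phi\in\Gamma_0$. The automorphism $a$ preserves $\bL$, $\bZ$ and root lengths, so $\chi_1\circ a=\chi_1$. Hence $\chi_1(h)=\chi_1(\gamma h)=\phi(\chi_1(h))$ for $h\in H$, and $\phi$ fixes $k_1$. Since $G$ is dense, $\phi$ determines $\gamma$.

Conversely, let $\phi\in\Aut(\Omega/k_1)$. Lemma~\ref{lem:compare} gives $\psi\phi\in\Gamma$ with $\chi_1\circ\psi=\chi_1$. The similarity induced by $\psi$ permutes the finite set $\Psi_1$, so its ratio is $1$ and $\psi$ is an algebraic automorphism. Thus $\Gamma_0\cong\Aut(\Omega/k_1)$. In particular, $\Aut(\Omega/k_1)$ permutes the eigenvalues of each $\Ad(g)$, so these are algebraic over $k_1$. As we are working in an envelope, $\Omega/k_1$ is algebraic. The fixed field $k_\infty$ of $\Aut(\Omega/k_1)$ is the perfect closure of $k_1$.

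In the untwisted case we take $k=k_1$. In the twisted case let $\sigma=a\pi\phi\in\Gamma$. It normalizes $\Gamma_0$, so $\phi$ preserves $k_\infty$, and we let $\theta$ be the restriction of $\phi^{-1}$. This does not depend on $\sigma$. The element $\sigma^2\in\Gamma_0$ has field part $\Fr\circ\phi^2$, so $\theta^2=\Fr$. We take $k=k_1\cap\theta(k_1)$. Then $\theta(k)=\theta(k_1)\cap k_1^p\subseteq k$. Every element of $k_\infty$ has a $p^n$-th power in $k$, so $k$ is infinite and has perfect closure $k_\infty$.

(ii) In the untwisted case, $\lambda(t)$ acts on $\bZ$ as an element of $C$. So it preserves $Z$, and $\eta(t)=\lambda(t)^2\in H$ by Lemma~\ref{lem:mu}.

In the twisted case put $s=\lambda(t^\theta)\,\pi(\lambda(t))\in\bS$. Since $\pi^2=\Fr$ and $\theta^2=\Fr$, this element is fixed by $\sigma$. It acts on the root groups of $\Psi_1$ by a scalar in $k$, say $\iota_1(c)$. The endomorphism $s-c$ of $\bZ$ commutes with $\bL$ and with $\sigma$, hence with $\pi\phi$. It kills the root groups of $\Psi_1$, and therefore those of $\overline{\Psi}_1=\Psi_2$. So $s$ acts as $c$, and $\eta(t)=s^2\in H$ by Lemma~\ref{lem:mu}. The last formula follows from $\bar\alpha\circ\pi=\alpha$ and $\alpha\circ\pi=p\bar\alpha$.
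\end{proof}

\section{Base change and descent}\label{sec:base}

\subsection{Closure over a small field}

We apply Lemma~\ref{lem:exponents} to the family $(e(\alpha))_{\alpha\in\Psi}$. We enlarge the resulting $q_0$ so that it is divisible by every power of $p$ which divides the level of a root in $\Psi$. Let $k_s$ be the separable closure of $k$ in $\Omega$, and put
\[ E_0=k_s^{q_0},\qquad E_1=E_0^{q_0},\qquad E=E_1^{pq_0}. \]
These fields are separably closed and stable under $\Aut(\Omega/k)$, and $\Omega$ is purely inseparable over them. If $k$ is perfect, they are all equal to $\Omega$.

\begin{definition}
Let $Y\subseteq\Omega^n$. For each finite extension $E'$ of $E$, take the Zariski closure of $Y\cap E'^n$ in $E'^n$, \emph{regarded as a finite-dimensional vector space over $E$}. We denote the union of these closures by $\hat Y$.
\end{definition}

The following properties are immediate from the definition.
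\begin{enumerate}[label={\rm(\alph*)}]
\item $\hat{Y\times Y'}=\hat Y\times\hat{Y'}$, and $\hat Y$ lies in the ordinary closure of $Y$.
\item If $f$ is a rational map over $\Omega$ which is regular on an open set $O$, then $f(\hat Y\cap O)\subseteq\hat{f(Y\cap O)}$. Indeed, once $E'$ contains the coefficients, $f$ is a map defined over $E$ which is regular on the open subset $O\cap E'^n$.
\item If $Y$ lies in an $E$-subspace $W$, then so does $\hat Y$. If moreover $f:W\to\Omega$ vanishes on $Y$ and is given on each finite-dimensional subspace by a polynomial in the $E$-coordinates, then $f$ vanishes on $\hat Y$.
\end{enumerate}
So $\hat Y$ is defined for subsets of any affine variety over $\Omega$, and the operation takes subgroups of $\bG$ to subgroups. By \eqref{eq:cell} and (b),
\begin{equation}\label{eq:hatcell}
\hat G\cap\bU=\hat U,\qquad\hat G\cap\bU^-=\hat{U^-}.
\end{equation}
The closure of $G\cap\bG(E')$ is the group of $E$-points of a smooth subgroup $\mathcal G_{E'}$ of the Weil restriction $\mathsf R_{E'/E}\bG$, and $\hat G$ is the union of the groups $\mathcal G_{E'}(E)$. We define $\mathcal H_{E'}\subseteq\mathsf R_{E'/E}\bL$ in the same way.

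\begin{lemma}\label{lem:maxtorus}
After conjugating the pinning by an element of $\bL$, we have $\bT(E)\subseteq\mathcal H_{E'}(E)$ for all large $E'$.
\end{lemma}
\begin{proof}
The group $G\cap\bG(E)$ is infinite, since it contains $\eta(t)$ for all nonzero $t\in k\cap E$. The identity components of the ordinary closures of the groups $G\cap\bG(E')$ increase with $E'$, so they stabilize. The limit is nontrivial and normalized by $G$, hence equal to $\bG$. By \eqref{eq:cell}, $H\cap\bL(E')$ is then dense in $\bL$ for large $E'$.

The canonical map $(\mathsf R_{E'/E}\bL)_\Omega\to\bL$ therefore maps $(\mathcal H_{E'})_\Omega$ onto $\bL$. Its kernel is unipotent, because $E'/E$ is purely inseparable \cite[\S A.5]{CGP}. Take a maximal torus of $\mathcal H_{E'}$ defined over $E$. It is split, and it maps isomorphically onto a maximal torus of $\bL$. We take this torus as $\bT$.
\end{proof}

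Such a change of pinning does not affect $\lambda$, $\eta$, the exponents $e(\alpha)$, or the field parts of the elements of $\Gamma$.

\subsection{The mixed building}

\begin{proposition}\label{prop:datum}
After conjugating the pinning by an element of $\bT$, the sets $V_\alpha=\{v\in\Omega\mid x_\alpha(v)\in\hat G\}$ form a mixing datum with $E\subseteq V_\alpha$. Moreover
\[ G\subseteq\bG(V)=\langle\hat U,\hat{U^-}\rangle\qquad\text{and}\qquad\bG(V)\cap\bU=\hat U. \]
\end{proposition}
\begin{proof}
\textbf{Step 1: Gauss decomposition.} Let $\bB_+$ and $\bB_-$ be opposite Borel subgroups containing $\bT$, and let $g=u_-tu_+\in\hat G$ with $u_\pm\in R_u\bB_\pm$ and $t\in\bT$. We claim that $u_\pm\in\hat G$.

Take $E'$ so large that $\mathcal G_{E'}(E)$ contains $g$ and $\bT(E)$. By Chevalley's theorem, $\mathcal G_{E'}$ is the stabilizer of a line $\langle d\rangle$ in a representation of $\mathsf R_{E'/E}\bG$. Let $\nu$ be a cocharacter of $\bT$ which is positive on the roots of $\bB_+$. It defines a cocharacter of $\mathcal G_{E'}$, so $d$ is a weight vector, say of weight $n$. The vectors $tu_+d$ and $u_-^{-1}d$ are proportional. The first involves only weights $\geq n$, and the second is $d$ plus terms of weight $<n$. So $u_-d=d$ and $u_-\in\hat G$. The same argument for $g^{-1}$ gives $u_+\in\hat G$.

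Since $G$ is dense, it follows that $\hat G\cap R_u\bB_+$ is dense in $R_u\bB_+$. By Lemmas~\ref{lem:torus} and~\ref{lem:maxtorus}, this group is the product of the $x_\alpha(V_\alpha)$ it contains. So every $V_\alpha$ is a nonzero $E$-subspace.

\textbf{Step 2: inverses.} Take nonzero $a\in V_\alpha$ and $b\in V_{-\alpha}$, and put $c=ab$. Step~1, applied to $x_\alpha(a)x_{-\alpha}(tb)$, gives
\[ a/(1+tc)\in V_\alpha\quad\text{for all }t\in E\text{ with }1+tc\neq0. \]
Let $n=[E(c):E]$. For $n$ distinct nonzero values of $t$ the elements $1/(1+tc)$ are linearly independent over $E$, since a relation would give a nonzero polynomial of degree $<n$ vanishing at $c$. So $aE(c)\subseteq V_\alpha$, and in particular $b^{-1}=a/c\in V_\alpha$.

Hence $n_\alpha(v)\in\hat G$ for all roots $\alpha$ and all $0\neq v\in V_\alpha$, and this element permutes the groups $x_\beta(V_\beta)$. We rescale the pinning so that $1\in V_\alpha$ for the simple roots. The elements $n_\alpha(1)$ then show that $V_\alpha$ depends only on the length of $\alpha$. So $V$ is a mixing datum.

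\textbf{Step 3: generation.} By \eqref{eq:hatcell} we have $\hat U=\prod_{\alpha\in\Psi}x_\alpha(V_\alpha)=\bG(V)\cap\bU$, and similarly for $\hat{U^-}$. Both groups are normalized by $x_\alpha(V_\alpha)$ when $\alpha$ is a root of $\bL$. So they generate a normal subgroup of $\bG(V)$. Since $\Psi$ contains roots of every length, this subgroup is $\bG(V)$. It contains $G=\langle U,U^-\rangle$.
\end{proof}

Let $U=Y_1\supseteq Y_2\supseteq\cdots$ be the lower central series. Let $Y$ be one of the $Y_j$, or $U^-$. Then $\hat Y$ is normalized by $\hat H$, which contains $\bT(E)$ and $\eta(k^\times)$. By Lemma~\ref{lem:torus},
\begin{equation}\label{eq:product}
\hat Y=\prod_\alpha x_\alpha(Y_\alpha),\quad\text{and every $Y_\alpha$ is a vector space over $E_0$}.
\end{equation}
Indeed, $Y_\alpha$ is stable under $E$ and under all $t^{e(\alpha)}$ with $t\in k^\times$. By Lemma~\ref{lem:exponents} it is then stable under $Ek^{q_0}=E_0$.

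\begin{proposition}\label{prop:stable}
The group $\Gamma$ preserves the groups $\hat{Y_j}$ and $\bG(V)$, and the set $\Delta(V)$.
\end{proposition}
\begin{proof}
Write $\gamma\in\Gamma$ as $f\phi$, where $f=a$ or $f=a\pi$ is a morphism. We have $\phi(k)\subseteq k^{1/p}$ by Proposition~\ref{prop:galois}, so $\phi(E)\subseteq E_0$. Let $Y$ be as above. By transport of structure and (b), $\gamma(\hat Y)$ lies in the closure of $\gamma(Y)=Y$ formed with $\phi(E)$ in place of $E$. By \eqref{eq:product} and (c), that closure lies in $\hat Y$. As this holds for all $\gamma$, the group $\Gamma$ preserves $\hat Y$. So it preserves $\bG(V)=\langle\hat U,\hat{U^-}\rangle$.

It remains to show that $\gamma(\bB)\in\Delta(V)$. Let $\nu$ be the sum of the positive coroots and $\nu'=f\circ\nu$. Then $\nu(E^\times)\subseteq\bG(V)$. So $\nu'(t)\in\bG(V)$ for all nonzero $t$ in the field $E\cap\phi(E)$, which is infinite because it contains the algebraic closure of the prime field. For $\bB_1$ in a dense open subset of the flag variety, $\nu'(t)\bB_1\nu'(t)^{-1}$ tends to $\gamma(\bB)$ as $t\to\infty$. Since $\bG(V)$ is dense, we can choose $\bB_1\in\Delta(V)$, and we can choose $\bB_2\in\Delta(V)$ opposite to $\gamma(\bB)$.

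The Borel subgroups opposite to $\bB_2$ form an affine space, in which the members of $\Delta(V)$ form the $E$-subspace $\bigoplus_{\alpha>0}V_\alpha$. Our curve maps infinitely many $t\in E$ into this subspace. By (b) and (c), applied with the parameter $1/t$, its limit lies in the subspace too.
\end{proof}

\subsection{Recovering the root group}

\begin{proposition}\label{prop:fixed}
We have $\hat U^\Gamma=U$.
\end{proposition}
\begin{proof}
\textbf{Step 1: reduction to a module.} By (a) and (b), the groups $\hat{Y_j}$ form a central series of $\hat U$. Fix $j$, put $M=\hat{Y_j}/\hat{Y_{j+1}}$, and let $N\subseteq M^\Gamma$ be the image of $Y_j$. It suffices to prove $N=M^\Gamma$. For then every element of $\hat{Y_j}{}^\Gamma$ lies in $Y_j\,\hat{Y_{j+1}}{}^\Gamma$, and we conclude by induction.

By \eqref{eq:product}, the coordinates identify $M$ with $\bigoplus_{\alpha\in\Psi}M_\alpha$, where $M_\alpha=Y_{j,\alpha}/Y_{j+1,\alpha}$ is a vector space over $E_0$. The element $\eta(t)\in H$ acts on $M_\alpha$ by $t^{e(\alpha)}$, preserves $N$ and commutes with $\Gamma$. By Lemma~\ref{lem:exponents}, the operators $[t]_c$ with $t\in k^{q_0}$ also preserve $N$ and commute with $\Gamma$. Using the idempotents $[1]_c$, we are reduced to proving that $N_c=[1]_cN$ is the group of fixed points of $\Gamma$ in $M_c=\bigoplus_{\alpha\in c}M_\alpha$, for each class $c$.

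\textbf{Step 2: the two halves.} Call $\alpha,\beta\in\Psi$ \emph{parallel} if $e(\alpha)/e(\beta)\in\mathbb Q$. This quotient is then the quotient of their levels. The function $e$ is linear and vanishes on the roots of $\bL$. So the product of the root groups in a parallel class is a subgroup normalized by $\bL$. In the untwisted case there is just one such subgroup. In the twisted case the even elements of $\Gamma$ preserve each of them. The odd elements move each of them to a different one, because $e(\bar\alpha)=\theta^{\pm1}e(\alpha)$.

Write $e(\alpha)=\theta^{n_\alpha}e_c$ for $\alpha\in c$. Let $c'$ be the set of $\alpha\in c$ for which $q_\alpha=\theta^{n_\alpha}$ is an integer, and $c''=c\setminus c'$. Each of these sets is empty or the intersection of $c$ with a parallel class. So the corresponding decomposition $M_c=M'\oplus M''$ is stable under $\Gamma_0$. In the untwisted case $M''=0$, and in the twisted case the odd elements swap $M'$ and $M''$. Either way, the projection
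\[ M_c^\Gamma\longrightarrow M'^{\,\Gamma_0} \]
is injective. Let $N'$ be the image of $N_c$. It is enough to prove that $N'=M'^{\,\Gamma_0}$.

\textbf{Step 3: a semi-linear action.} We make $M'$ into a vector space over $E_1$ by
\[ t*(v_\alpha)_{\alpha\in c'}=(t^{q_\alpha}v_\alpha)_{\alpha\in c'}. \]
The fixed field of $\Aut(\Omega/k)$ in $E_1$ is $F_1=k^{q_0^2}$. For $t\in F_1$ the operator $[t]_c$ acts on $M'$ as $t*$, so $N'$ is an $F_1$-subspace.

The level of $\alpha\in c'$ is $q_\alpha l$ for a fixed integer $l$. For $t\in E_0^\times$, the element $\lambda(t)$ therefore acts on $M'$ as $t^l*$. If $\gamma\in\Gamma_0$ has field part $\phi$, then $\gamma(\lambda(t))=\lambda(\phi(t))$, and so $\gamma(t^l*v)=\phi(t^l)*\gamma(v)$. By Lemma~\ref{lem:exponents}(i), the additive span of the elements $t^l$ contains $E_1$. Hence $\Gamma_0$ acts semi-linearly on the $E_1$-space $(M',*)$.

\textbf{Step 4: $N'$ spans $M'$.} Let $f:M'\to E_1$ be a $*$-linear form which vanishes on $N'$, with components $f_\alpha$. Each $q_\alpha$ divides $q_0$, and $E\subseteq E_1^{q_0}$. Therefore
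\[ f_\alpha(tv)^{q_0}=t^{q_0/q_\alpha}f_\alpha(v)^{q_0}\quad\text{for }t\in E,\ v\in M_\alpha. \]
So $f^{q_0}$ defines an additive function on $\bigoplus_\alpha Y_{j,\alpha}$ which is a polynomial on each finite-dimensional $E$-subspace. It vanishes on the coordinates of $Y_j$. By (c) it vanishes on those of $\hat{Y_j}$, that is, $f=0$.

Thus $N'$ contains a basis of $(M',*)$. This basis is fixed by $\Gamma_0$. So a vector fixed by $\Gamma_0$ has its coordinates in $F_1$, and lies in $N'$.
\end{proof}

\section{The classification}\label{sec:main}

\subsection{Informal statement of the theorems}

Under our standing hypotheses, we can now say the following.

\begin{theorem*}
Every linear Moufang set arises by descent from a split building of mixed type.
\end{theorem*}

The descent has at most two stages. The first is Galois descent, by $\Gamma_0$. The second, by $\Gamma/\Gamma_0$, is the counterpart for buildings of the twisted descent in \cite[\S2.3]{Naert}. The precise statement is Theorem~\ref{thm:descent}.

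\begin{theorem*}
Every linear Moufang set is algebraic, mixed or twisted.
\end{theorem*}

The precise statement is Theorem~\ref{thm:list}. As in Tits' classification of semi-simple groups \cite{Tits66}, we do not enumerate the anisotropic kernels, which depend on the arithmetic of the field.

\begin{theorem*}
A linear Moufang set determines its algebraic group.
\end{theorem*}

The precise statement is Theorem~\ref{thm:unique}.

\subsection{Descent from a mixed building}

\begin{theorem}\label{thm:descent}
Let $X$ be an infinite proper Moufang set. The following are equivalent.
\begin{enumerate}[label={\rm(\roman*)}]
\item $X$ is linear and has nilpotent root groups.
\item $X\cong\Delta(V)^\Gamma$ for a descent datum $(\bG,V,\Gamma)$ of rank one.
\end{enumerate}
The datum can be chosen such that the even part $\Gamma_0$ of $\Gamma$, which has index at most $2$, maps isomorphically onto the absolute Galois group $\Aut(\Omega/k)$ of a field $k$.
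\end{theorem}
\begin{proof}
Lemma~\ref{lem:converse} shows that (ii) implies (i). Assume (i), and take $\bG$, $V$, $\Gamma$ and $k$ as constructed above. We will show that $\Delta(V)^\Gamma=\{\bP_x\mid x\in X\}$. The root groups then agree by Propositions~\ref{prop:datum} and~\ref{prop:fixed}.

\textbf{Step 1: the fixed members of type $J$ are the $\bP_x$.} The $\bP_x$ are fixed, and they lie in $\Delta(V)$ because $G\subseteq\bG(V)$. Conversely, let $\bQ\in\Delta(V)^\Gamma$ have type $J$. Since $G$ is dense, we may assume after conjugation by $G$ that $\bQ$ is opposite to $\bP$. Then $\bQ=u\bP^-u^{-1}$ for a unique $u\in\hat U$. This element is fixed by $\Gamma$, so $u\in U$ by Proposition~\ref{prop:fixed}.

\textbf{Step 2: the minimal fixed members all have the same type.} This holds for $\Gamma_0$ as well as for $\Gamma$. Let $\bQ$ and $\bQ'$ be minimal. After conjugating $\bQ'$ by $G$, they contain opposite Borel subgroups. The projections $\proj_\bQ\bQ'$ and $\proj_{\bQ'}\bQ$ are fixed, so they equal $\bQ$ and $\bQ'$. This means that $\bQ$ and $\bQ'$ are opposite. So any two minimal members, distinct or not, have opposite types, and the claim follows.

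\textbf{Step 3: this type is $J$, and $J$ is a single orbit of $\Gamma$.} Let $\bQ\subseteq\bP$ be minimal in $\Delta(V)^\Gamma$, of type $I\supseteq J$, and let $O\subseteq J$ be an orbit. Suppose $I\neq O$, and let $\bR\supseteq\bQ$ have type $I\setminus O$. Then $\bR\in\Delta(V)^\Gamma$ and $\bQ=\bP\cap\bR$. Take a $G$-conjugate $\bQ'$ opposite to $\bQ$. The fixed member $\proj_\bR\bQ'$ does not contain $\bQ$, so it contains a minimal one $\bQ''\neq\bQ$. Let $\bP''\supseteq\bQ''$ have type $J$. Since $\bQ''=\bP''\cap\bR$, we have $\bP''\neq\bP$. By Step~1 these two groups are opposite, so $\bP''\cap R_u\bP=1$. But $\bP''$ contains $R_u\bR$, and $R_u\bR\cap R_u\bP$ contains the highest root group of a Borel subgroup of $\bQ$. This contradiction shows that $I=J=O$.

The type of any member of $\Delta(V)^\Gamma$ is a nonempty $\Gamma$-stable subset of $I$. So it is $J$, and Step~1 finishes the proof.
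\end{proof}

\subsection{Algebraic, mixed and twisted Moufang sets}

\begin{theorem}\label{thm:list}
Let $X$ be an infinite, proper, linear Moufang set with nilpotent root groups. Then $X\cong\Delta(V)^\Gamma$, where one of the following holds.
\begin{enumerate}[label={\rm(\roman*)}]
\item \emph{Algebraic case.} $X$ is the set of proper parabolic $\ell$-subgroups of an absolutely simple algebraic group of relative rank one over a field $\ell$, and the root groups are the groups of $\ell$-points of their unipotent radicals.
\item \emph{Mixed case.} We have $p=2$ and $\Gamma=\Gamma_0$, the type of $\bG$ is $\mathsf A_1$, $\mathsf B_n$, $\mathsf C_n$ or $\mathsf F_4$, and $J$ is a single node. In type $\mathsf F_4$ it is an end node.
\item \emph{Twisted case.} $\Delta(V)^{\Gamma_0}$ is a Moufang polygon, and $X$ is the set of absolute flags of a polarity. The polygon is a split quadrangle of mixed type with $p=2$, a split hexagon of mixed type with $p=3$, or a quadrangle formed by the Galois-fixed vertices of the two end types in a building of type $\mathsf F_4$ with $p=2$.
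\end{enumerate}
\end{theorem}

The first two classes in (iii) are the Suzuki--Tits and Ree--Tits Moufang sets. The third is the situation studied in \cite{MVM99,MVM06,DSW}.

\begin{proof}
We keep the datum from the proof of Theorem~\ref{thm:descent}. Write the elements of $\Gamma_0$ as $a_\phi\phi$. By density, there is a finite subset of $G$ which is fixed pointwise by no nontrivial algebraic automorphism. So $a_\phi=1$ for $\phi$ in an open subgroup of $\Aut(\Omega/k)$, and the cocycle $(a_\phi)$ is continuous.

\textbf{Step 1: one field.} Suppose that $\Gamma=\Gamma_0$ and that all $V_\alpha$ equal a field $K$. It is separably closed, since it contains $E$. Let $\gamma=a_\phi\phi\in\Gamma$. As $\gamma$ preserves $\Delta(V)$, we can compose it with an inner automorphism from $\bG(V)$ so that it preserves $\bT$ and $\bB$. The result has the form $x_\alpha(v)\mapsto x_{\tau\alpha}(c_\alpha\phi(v))$ on the simple root groups, for a diagram symmetry $\tau$, and $c_\alpha\phi(K)=K$. Hence $c_\alpha\in K$ and $\phi(K)=K$, and $a_\phi$ is defined over $K$.

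Galois descent now gives a form of $\bG$ over $\ell=K\cap k_\infty$. Its proper parabolic $\ell$-subgroups are the members of $\Delta(V)^\Gamma$, so it has relative rank one. Also $U=\bU(K)^\Gamma$ is the group of $\ell$-points of $\bU$. This is case (i).

\textbf{Step 2: the other untwisted cases.} By Lemma~\ref{lem:fields}, either $p=2$ and the type is as in (ii), or $p=3$ and the type is $\mathsf G_2$. These diagrams have no symmetries, so $J$ is a single node. We must exclude $\mathsf G_2$ and the inner nodes of $\mathsf F_4$.

In these cases $\bL$ has a quotient $\mathsf{PGL}_d$ with $d$ prime to $p$, namely $d=2$ for $\mathsf G_2$ and $d=3$ for $\mathsf F_4$. For its roots, $V_\alpha$ is a field $K$ by Lemma~\ref{lem:fields}. The corresponding factor of the residue of $\bP$ is the building of $\mathsf{PGL}_d(K)$, on which $\Gamma$ acts preserving types. As in Step~1, we obtain a Severi--Brauer variety over $\ell=K\cap k_\infty$. It has no rational point, since $\bP$ is minimal in $\Delta(V)^\Gamma$.

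On the other hand, $\Gamma$ defines a form of $\bG$ over $k_\infty$ with a parabolic subgroup of type $J$. By the tables in \cite{Tits66}, an isotropic group of type $\mathsf G_2$ is split, and so is a group of type $\mathsf F_4$ with a distinguished inner node. So our variety is split by the purely inseparable extension $k_\infty/\ell$. Its Brauer class is then killed both by $d$ and by a power of $p$, and the variety has a rational point after all. This contradiction leaves case (ii).

\textbf{Step 3: twisted $\mathsf B_2$ and $\mathsf G_2$.} In the twisted case $J$ consists of two nodes. An odd element $\sigma\in\Gamma$ acts on $\Delta(V)^{\Gamma_0}$ as an involution which swaps them, with fixed set $X$. If $\bG$ has rank two, then $\bL=\bT$, and $\Gamma_0$ acts continuously and semi-linearly on each $E$-space $x_\alpha(V_\alpha)$. By Hilbert's Theorem 90 there are nontrivial fixed elements. We rescale the pinning so that $x_\alpha(1)$ is such an element for each simple root. Then all $a_\phi$ are trivial. By the Bruhat decomposition, $\Delta(V)^{\Gamma_0}=\Delta(V')$ for the mixing datum $V'_\alpha=V_\alpha\cap k_\infty$.

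\textbf{Step 4: twisted $\mathsf F_4$.} Number the nodes consecutively, so that $J=\{1,4\}$ or $J=\{2,3\}$. The residue of $\bP$ in $\Delta(V)$ is a generalized quadrangle or digon. Suppose that $\Gamma_0$ fixes a vertex $v$ of this residue. Then $v$ and $\sigma v$ are at odd distance, so there is a unique shortest path between them. Its middle edge is fixed by $\Gamma$, contrary to the minimality of $\bP$. Hence $\bP$ is minimal in $\Delta(V)^{\Gamma_0}$ too. By Step~2 in the proof of Theorem~\ref{thm:descent}, all members of $\Delta(V)^{\Gamma_0}$ have their type in $J$.

If $J=\{2,3\}$ and $\bR\supseteq\bP$ has type $\{2\}$, then $\proj_\bR\bP^-$ is fixed by $\Gamma_0$ and has type $\{2,4\}$. So $J=\{1,4\}$. Every fixed vertex lies on infinitely many fixed edges, because the projections onto it of the $\bP_x$ in general position are dense in a flag variety of positive dimension. The fixed point theorem for Moufang buildings \cite[Theorems 22.20 and 24.31]{MPW} requires only that each fixed panel lies in three fixed chambers, and it says that the fixed simplices then form a Moufang building of the relative type. For the nodes $\{1,4\}$ of $\mathsf F_4$, this type is $\mathsf B_2$.
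\end{proof}

\begin{corollary}\label{cor:main}
Let $X$ be an infinite, proper, linear Moufang set with nilpotent root group $U$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $U$ has no elements of order $2$, then $X$ is algebraic or a Ree--Tits Moufang set. If $U$ has no elements of order $3$ either, then $X$ is algebraic.
\item The class of $U$ is at most $3$, and at most $2$ outside the twisted case.
\item If $U$ is abelian, then $X$ is the Moufang set of a quadratic Jordan division algebra.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) In characteristic $p$, the group $U$ is a $p$-group.

(ii) In the algebraic and mixed cases all levels are at most $2$. In the twisted cases, the commutator relations show that $[\bU,[\bU,\bU]]$ lies in the product of the root groups of the highest long and the highest short root, which is central.

(iii) The group $\bU$ is abelian. By the commutator relations, either all roots in $\Psi$ have level $1$, or $p=2$ and $J$ is the short end node of $\mathsf B_n$ or $\mathsf C_n$. The special isogenies between the types $\mathsf B_n$ and $\mathsf C_n$ reduce the second case to the first. In the first case $(\bU,\bU^-)$ is a Jordan pair \cite{Loos}. Explicitly, an element $1\neq u\in U$ makes the vector group $\bU$ into a quadratic Jordan algebra with unit $u$, in which $x$ is invertible if and only if $x\bP^-x^{-1}$ is opposite to $\bP^-$, and $\mu(u)$ acts on these parabolic subgroups by $x\mapsto-x^{-1}$. So $U$ is an additive subgroup which contains the unit and the inverses of all its nonzero elements. By Hua's identity
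\[ Q_xy=x-\big(x^{-1}+(y^{-1}-x)^{-1}\big)^{-1}, \]
it is a Jordan division subalgebra over the prime field. The Moufang set attached to it in \cite{DMW} is $X$.
\end{proof}

\begin{remark}
The theorems apply to any linear group with a split saturated BN-pair of rank one, provided that the associated Moufang set is infinite and proper; the action need not be faithful. Indeed, the kernel of the action normalizes each root group and meets it trivially. So the little projective group is the quotient of the group generated by the root groups by its center, and it is again linear.
\end{remark}

\subsection{Uniqueness}

\begin{theorem}\label{thm:unique}
Let $X$ be an infinite, proper, linear Moufang set with nilpotent root groups, and let $\rho:G\to\bG$ and $\rho':G\to\bG'$ be envelopes over $\Omega$ and $\Omega'$. Then $\rho'=\psi\circ\phi\circ\rho$ for a field isomorphism $\phi:\Omega\to\Omega'$ and a bijective isogeny $\psi$.
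\end{theorem}
\begin{proof}
A nontrivial $H$-invariant subgroup of a minimal subgroup is minimal. So we can choose $Z$ in \S\ref{sec:center} to be minimal for both envelopes. The ring $\Lambda$ depends only on $Z$ and $H$. Proposition~\ref{prop:trace} gives embeddings $\iota_1$ and $\iota_1'$ of its center, with
\[ \chi_1(\rho h)=\iota_1(\Trd h),\qquad\chi_1'(\rho'h)=\iota_1'(\Trd h). \]
Extend $\iota_1'\iota_1^{-1}$ to $\Omega$ and apply Lemma~\ref{lem:compare}. The power of $\Fr$ which appears there can be absorbed into $\phi$.
\end{proof}

\section{Historical notes and references}\label{sec:history}

\subsection{1960--1990}

The groups of Suzuki and Ree showed early on that rank one allows more than the algebraic groups. The finite Moufang sets were determined in 1972 by Shult \cite{Shult} and by Hering, Kantor and Seitz \cite{HKS}, up to the identification of the groups of Ree type, which was completed by Thompson and Bombieri. The proper ones belong to $\mathsf{PSL}_2$, $\mathsf{PSU}_3$ and the Suzuki and Ree groups. This covers the case that we have left out. The buildings of mixed type appear in Tits' classification in rank at least three \cite{Tits74}.

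\subsection{1990--2026}

Tits introduced Moufang sets in \cite{Tits92}. Timmesfeld \cite{Tim} studied essentially the same objects, with nilpotent root groups, as abstract rank one groups. De Medts and Weiss \cite{DMW} attached a Moufang set to every quadratic Jordan division algebra, and it is a well-known conjecture that all proper Moufang sets with abelian root groups arise in this way. Corollary~\ref{cor:main}(iii) is its linear case. Boelaert, De Medts and Stavrova \cite{BDS} extended the construction to structurable division algebras. The examples of type $\mathsf F_4$ in characteristic $2$ are due to M\"uhlherr and Van Maldeghem \cite{MVM06} and to Callens and De Medts \cite{CDM}. De Medts, Segev and Weiss \cite{DSW} observed that all known proper Moufang sets are fixed point buildings of Moufang buildings. Theorem~\ref{thm:descent} turns this observation into a theorem for linear groups with nilpotent root groups.

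Earlier classifications of infinite Moufang sets mostly start from a topology or a field. Examples of the first kind are the doubly transitive Lie groups \cite{Kramer} and certain boundaries of locally finite trees \cite{CapDM}. Two results of the second kind are closest to ours. Gr\"uninger \cite{Gru} proves that a special Moufang set with abelian root groups is Jordan if the root group has finite dimension over a field of $H$-endomorphisms containing infinitely many elements of the centroid, under extra conditions in characteristic $2$. Prasad \cite{Prasad}, following work of Caprace--Marquis and Abramenko--Zaremsky, shows that weakly split spherical Tits systems are standard, under natural conditions, in the group of $k$-points of a quasi-reductive group and in dense subgroups containing all its root groups. There the field and the full root groups are part of the hypotheses, whereas we have to construct them.

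\subsection{Origin of the methods}

Proposition~\ref{prop:closure} runs parallel to the first part of Prasad's argument. Finding a field from the action on a minimal unipotent subgroup is an idea used for finite groups by Larsen and Pink \cite{LP}. The comparison of a group with its transforms under field embeddings, as in Lemmas~\ref{lem:exponents} and~\ref{lem:compare}, goes back to Borel and Tits \cite{BT73}, and in the algebraic case Theorem~\ref{thm:unique} is a special case of their main theorem. Step~1 of Proposition~\ref{prop:datum} belongs to the dynamic method of \cite[\S2.1]{CGP}. The pairs of additive groups in Lemma~\ref{lem:fields} are familiar from pseudo-reductive groups \cite{CGP}, and from the work of Nuzhin and Stepanov \cite{NS} on groups between two Chevalley groups. The point of view that a twisted group becomes a mixed group after base change is taken from \cite{Naert}.

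\end{document}
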